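# The elliptic Grothendieck–Teichmüller group: profinite generation and the elliptic double shuffle relations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Enriquez's profinite elliptic Grothendieck–Teichmüller group is $\widehat B_3\rtimes\widehat{GT}$. This is the profinite form of his generation conjecture. The pro-2 form also holds. We deduce that every pro-2 solution of the elliptic Grothendieck–Teichmüller equations comes from the arithmetic fundamental group of the moduli space of elliptic curves. In characteristic zero we prove the conjectured inclusion $\mathfrak{grt}_{ell}\subset\mathfrak{ds}_{ell}$, the elliptic analogue of Furusho's theorem.

## 1. Introduction

Lochak, Matthes and Schneps [LMS] ask for a complete set of algebraic relations among elliptic multizetas. There are two candidates. Enriquez's elliptic associator relations are governed by a group $GT_{ell}$, with graded Lie algebra $\mathfrak{grt}_{ell}$. The elliptic double shuffle relations are governed by a Lie algebra $\mathfrak{ds}_{ell}$.

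Enriquez [En] defined profinite, pro-$\ell$ and prounipotent versions of $GT_{ell}$ by the same equations. Each sits in a split exact sequence
$$1\to R_{ell}\to GT_{ell}\to GT\to 1 .$$
The kernel $R_{ell}$ contains the mapping class group $\Gamma\cong B_3$ of a torus with one boundary component. Two conjectures are singled out in [LMS, §1.3].

* **Generation.** $\Gamma$ is dense in $R_{ell}$. This says that the elliptic associator relations are complete relative to genus zero. Enriquez stated it for the prounipotent version, where it means that $\operatorname{Lie}R_{ell}$ is generated by $\mathfrak{sl}_2$ and the Eisenstein derivations $\varepsilon_{2k}$.
* **Elliptic Furusho theorem.** $\mathfrak{grt}_{ell}\subset\mathfrak{ds}_{ell}$.

### Previous results

Enriquez showed that the discrete version of $R_{ell}$ is $\Gamma$. Asada [As] proved that the profinite completion of $\Gamma$ acts faithfully on the free profinite group of rank two. Hoshi and Iijima [HI] proved the pro-2 analogue. These results give injectivity of $\widehat\Gamma\to R_{ell}$.

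To my knowledge, density was not known for any completion. The Lie algebra statement has been checked in low depth or degree [Br, LMS, NQ]. The results of [MN, Bo] concern automorphisms of groups that already contain the mapping class group, so they do not address this question.

Schneps [Sc] proved the second conjecture for the subalgebra generated by the Eisenstein derivations and Enriquez's copy of $\mathfrak{grt}$. She left the general case open.

In genus zero, the Deligne–Drinfeld conjecture was proved in 2026 [OA], and Willwacher [Wi] gave explicit free generators of $\mathfrak{grt}(\mathbb F_2)$.

### New results

**Theorem A.** *In the profinite setting and in the pro-2 setting, the map $\widehat\Gamma\to R_{ell}$ is an isomorphism. Hence $GT_{ell}\cong\widehat\Gamma\rtimes GT$.*

In the pro-2 setting, $\widehat\Gamma$ is obtained by pro-2 completing the pure braid subgroup. The proof gives an explicit inverse map.

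Let $\mathcal M$ be the moduli space over $\mathbb Q$ of elliptic curves with a nonzero tangent vector at the origin. Enriquez constructed a homomorphism $\pi_1(\mathcal M)\to GT_{ell}$ compatible with $\widehat\Gamma\to R_{ell}$ and $G_{\mathbb Q}\to GT$. By Theorem A, its profinite version is an isomorphism if and only if $G_{\mathbb Q}\to\widehat{GT}$ is. At the prime 2 we obtain a complete answer.

**Theorem B.** *Let $\Omega$ be the maximal Galois 2-extension of $\mathbb Q$ unramified outside $2$ and $\infty$. In the pro-2 setting,*
$$GT\cong\operatorname{Gal}(\Omega/\mathbb Q),\qquad GT_{ell}\cong\widehat\Gamma\rtimes\operatorname{Gal}(\Omega/\mathbb Q),$$
*and $\pi_1(\mathcal M)\to GT_{ell}$ is surjective.*

**Theorem C.** *Regard elements of $\mathfrak{grt}_{ell}$ as derivations of the free Lie algebra on $a,b$ over $\mathbb Q$. Then $D\mapsto D(a)$ embeds the positive-degree part of $\mathfrak{grt}_{ell}$ in $\mathfrak{ds}_{ell}$.*

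The part of degree zero is $\mathfrak{sl}_2$. Theorem B uses Willwacher's theorem, quoted in §4. Theorems A and C do not.

### What is not proved

I do not prove the prounipotent generation conjecture, nor the completeness conjectures of [LMS] for the double shuffle relations. By Theorem A, the prounipotent generation conjecture is equivalent to the Zariski density of the pro-2 group $R_{ell}$ in its prounipotent counterpart. The proof below does not transfer, because an involution of a free prounipotent group has a large fixed subgroup, so the argument of Lemma 2 fails.

### Method and credits

An element of $R_{ell}$ commutes with the involution $-1$ of the elliptic curve $E$. This forces it to preserve the fundamental group of the locus of configurations $(-z,0,z)$. One can then exchange $\wp(z)$ with a branch point of $E\to\mathbb P^1$. In this way the configuration spaces of one curve detect the whole Legendre family.

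Multiplication by 2 is used here as in [As]. Torsion elements of profinite groups and their centralizers were used in Grothendieck–Teichmüller theory in [LS, Bo]. The commutator construction of §4 adapts Sharifi's construction for odd primes [Sh]. The module of §5 is modelled on the two-variable polylogarithms of [Fu] and on the Dunkl-type representations of [CEE].

## 2. Torus braid groups

In §§2–3 a hat denotes either the profinite or the pro-2 completion, fixed throughout. In the pro-2 case, a group of braids is completed by giving its pure subgroup the pro-2 topology. The free product in the relevant category is written $\amalg$. We use the following theorem of Herfort and Ribes [HR]; see also [RZ, Theorem 9.1.12].

**(HR)** *In $A\amalg B$, every element of finite order is conjugate into $A$ or $B$. The centralizer of a nontrivial element of $A$ is contained in $A$.*

### The groups

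Suppose a finite group $V$ acts on a space $X$ with base point $x_0$. The orbifold fundamental group $\pi_1[X/V]$ consists of pairs formed by an element $v\in V$ and a homotopy class of paths from $x_0$ to $vx_0$.

Let $E=\mathbb C/\mathbb Z[i]$, and let $C_n$ be the space of $n$ distinct ordered points of $E$, modulo translation. The base configuration consists of increasing real points in a small disc $U$ centred at $0$. Put
$$P_n=\pi_1(C_n),\qquad B_{1,n}=\pi_1[C_n/S_n],\qquad Q_n=\pi_1[C_n/(S_n\times\{\pm1\})].$$

Call an element *local* if it is represented by a path of configurations in $U$. The local elements of $B_{1,n}$ form the image of the Artin braid group $B_n$. Those of $Q_n$ are generated by $B_n$ and the element $\zeta$ that pairs $-1$ with the rotation through $\pi$. The element $\zeta$ commutes with $B_n$, and $\zeta^2\in B_n$.

For $n\ge3$, forgetting a point gives an exact sequence
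$$1\to\widehat F\to\widehat P_n\to\widehat P_{n-1}\to1,\tag{1}$$
where $F$ is the fundamental group of $E$ minus $n-1$ points. Indeed, the discrete sequence splits by doubling a point, $F$ is finitely generated, and the action on $H_1(F,\mathbb F_2)$ is unipotent. So exactness survives both completions.

Put $W=B_{1,2}=\pi_1[(E\setminus0)/\pm1]$. The function $\wp$ identifies this orbifold with a plane having three cone points $e_1,e_2,e_3$ of order two. Thus
$$W=\langle s_1,s_2,s_3\mid s_1^2=s_2^2=s_3^2=1\rangle ,$$
and we may take the generator of $B_2$ to be $\sigma=s_1s_2s_3$.

The group $\Gamma=\langle\tau_1,\tau_2\rangle$ acts faithfully on $W$ by Artin's formulas [FM, §§8.1, 9.4]:
$$\tau_i:\quad s_i\mapsto s_is_{i+1}s_i^{-1},\qquad s_{i+1}\mapsto s_i .$$
Let $\Gamma^0=\ker(\Gamma\to S_3)$ be its pure subgroup.

Let $j_n:P_2\to P_n$ replace the second point by a tiny cluster of $n-1$ points. The group $B_{1,n}$ is generated by $B_n$ and $j_n(P_2)$.

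**Definition.** Let $\mathcal R$ be the group of automorphisms $\phi$ of $\widehat W$ with the following two properties.

1. $\phi$ preserves $\widehat P_2$ and fixes $\sigma$.
2. For $n=3,4$ there is an automorphism $\phi_n$ of $\widehat B_{1,n}$ that fixes $B_n$ pointwise and satisfies $\phi_nj_n=j_n\phi$.

Put $\phi_2=\phi$.

Enriquez's group consists of quadruples $(\lambda,f,g_+,g_-)$ and acts on every $\widehat B_{1,n}$ [En]. An element $(1,1,g_+,g_-)$ of $R_{ell}$ fixes $B_n$ and sends the two generators $X^\pm$ of $j_n(P_2)$ to $g_\pm(X^+,X^-)$. We therefore have maps
$$\widehat\Gamma\to R_{ell}\subset\mathcal R .$$
For Theorem A it suffices to prove that the composite is bijective.

### Compatibilities

Choose the cluster defining $j_n$ to be symmetric about $0$. Then $j_n$ extends to a homomorphism $W\to Q_n$. On finite groups, it sends $-1$ to the product of $-1$ with the permutation reversing the cluster. The element $j_n(\sigma)$ is local.

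**Lemma 1.** *Let $\phi\in\mathcal R$ and $n=3,4$. Then $\phi_n$ extends to an automorphism of $\widehat Q_n$ that fixes all local elements and satisfies $\phi_nj_n=j_n\phi$ on $\widehat W$. Every forgetful map $\widehat P_n\to\widehat P_{n-1}$ intertwines $\phi_n$ and $\phi_{n-1}$.*

*Proof.* We have $\zeta=j_n(\sigma)\delta$, where $\delta\in B_n$ is the half twist of the cluster. Since $\delta$ commutes with $j_n(P_2)$,
$$\zeta j_n(g)\zeta^{-1}=j_n(\sigma g\sigma^{-1})\qquad(g\in\widehat P_2).$$
So $\phi_n$ commutes with conjugation by $\zeta$ on $j_n(\widehat P_2)$. It also does so on $B_n$, and it fixes $\zeta^2$. Hence it extends by $\zeta\mapsto\zeta$. This gives the first assertion.

By the fibration sequences, the subgroup of $B_{1,n}$ fixing the last label is generated by $j_n(P_2)$ and local braids. Forgetting the last point takes $j_n$ to $j_{n-1}$ and local braids to local braids. It therefore intertwines $\phi_n$ and $\phi_{n-1}$. The other forgetful maps are obtained from this one by conjugating with local braids. ∎

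## 3. Proof of Theorem A

By (HR), an element $\phi\in\mathcal R$ permutes the conjugacy classes of $s_1,s_2,s_3$. Let $\mathcal R^0$ be the kernel of the resulting map $\mathcal R\to S_3$. Since $\Gamma\to S_3$ is onto, it suffices to show that $\widehat{\Gamma^0}\to\mathcal R^0$ is bijective. Fix $\phi\in\mathcal R^0$.

### Step 1. The midpoint locus is preserved

Consider the map
$$m:E\setminus E[2]\to C_3,\qquad z\mapsto(-z,0,z),$$
with base point $z_0>0$ small. Let $M\subset\widehat P_3$ be the closure of the image of $\pi_1(E\setminus E[2])$.

The involution $(z_1,z_2,z_3)\mapsto(-z_3,-z_2,-z_1)$ fixes the image of $m$ pointwise. Paired with the constant path, it defines a local element $\theta\in Q_3$.

**Lemma 2.** *$M$ is the centralizer of $\theta$ in $\widehat P_3$. In particular $\phi_3(M)=M$.*

*Proof.* Clearly $M$ centralizes $\theta$. Conversely, let $g\in\widehat P_3$ centralize $\theta$.

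Let $p_{ij}:C_3\to E\setminus0$ be the map $z_j-z_i$, and let $h_{ij}\in H_1(E,\mathbb F_2)$ be the class of $p_{ij}(g)$. The involution exchanges $p_{12}$ and $p_{23}$. So $h_{12}=h_{23}$, and $h_{13}=h_{12}+h_{23}=0$.

The map $p_{13}m$ is multiplication by 2. This is the covering of $E\setminus 0$ corresponding to $\ker(P_2\to H_1(E,\mathbb F_2))$. Hence $p_{13}(g)\in p_{13}(M)$. After multiplying $g$ by an element of $M$, we may assume that $p_{13}(g)=1$.

By (1), $g$ now lies in $\widehat F$, where $F=\pi_1(E\setminus\{\pm z_0\},0)$. The involution acts on this fibre as $-1$. The quotient orbifold is a plane with four cone points, one of which is the base point. Thus $F\rtimes\langle\theta\rangle$ is a free product of four groups of order two, and $\langle\theta\rangle$ is one of the factors. By (HR), $g\in\langle\theta\rangle\cap\widehat F=1$.

The last assertion follows because $\phi_3$ fixes $\theta$. ∎

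### Step 2. A moving point in the $\wp$-plane

Let
$$Y=\{(w,-z,0,z)\ :\ z\notin E[2],\ w\ne0,\pm z\}\subset C_4,$$
with base point satisfying $0<z_0\ll-w_0\ll1$. The group $V$ generated by the transposition $(24)$ and $-1$ acts on $Y$ by independent sign changes of $w$ and $z$. Put $G=\pi_1[Y/V]\subset Q_4$, and let $\overline G$ be its closure in $\widehat Q_4$.

The space $Y$ is the pullback along $m$ of the fibration $C_4\to C_3$ that forgets the first point. By (1), $\overline G\cap\widehat P_4$ is the preimage of $M$. The group $\overline G$ is generated by this subgroup and by local elements. Lemmas 1 and 2 therefore give
$$\phi_4(\overline G)=\overline G.$$

Put $x=\wp(w)$ and $y=\wp(z)$. Then $[Y/V]$ fibres over the plane $y\in\mathbb C\setminus\{e_1,e_2,e_3\}$, whose fundamental group we call $K$. The fibre is the $x$-plane, with cone points $e_1,e_2,e_3$ and a puncture at $y_0$. Its fundamental group is
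$$\Pi=W*\langle t\rangle .$$
Here $W$ is embedded by $j_4$, and $t$ is a local loop around $y_0$.

We choose $t$ as follows. The loop $\sigma$ bounds a disc containing the $e_i$, and $y_0$ lies outside it. Enlarge this disc by a thin finger that starts next to $x_0$ and reaches $y_0$. We obtain a disc $\mathcal D$ with $x_0\in\partial\mathcal D$, for which $s_1,s_2,s_3,t$ is a standard system of loops. Its boundary is $c=\sigma t$.

By (1), the closure of $\Pi$ in $\overline G$ is $\widehat\Pi$. By Lemma 1, $\phi_4$ restricts on it to
$$\Phi=\phi\amalg\mathrm{id}\quad\text{on }\ \widehat\Pi=\widehat W\amalg\overline{\langle t\rangle}.$$

Moving $y$ inside $\mathcal D$, with $x=x_0$ fixed, gives a section $K\to G$. Conjugation by $k\in K$, written $\operatorname{Ad}k$, is then the usual point-pushing action on $\Pi$. To describe it, define $p,q:\Pi\to W$ by
$$p:(s_1,s_2,s_3,t)\mapsto(s_1,s_2,s_3,1),\qquad q:(s_1,s_2,s_3,t)\mapsto(s_1,s_2,1,s_3).$$
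The map $p$ fills in $y_0$. The map $q$ erases $e_3$ and makes $y_0$ the third cone point. Point-pushing has the following properties.

1. $K$ commutes with $c$.
2. $p\circ\operatorname{Ad}k=p$.
3. $q\circ\operatorname{Ad}k=\beta(k)\circ q$, where the homomorphism $\beta:K\to\Gamma^0$ regards a loop of $y$ as a braid on $e_1,e_2,y$.
4. A suitably oriented loop $a\in K$ around $e_3$ acts as the twist $T$ that fixes $s_1,s_2$ and conjugates $s_3,t$ by $u=s_3t$.

These properties extend to the completions by continuity.

### Step 3. The conjugacy class of the twist is preserved

The map $(w,-z,0,z)\mapsto(-z,z)$ induces a homomorphism $\rho:\overline G\to\widehat W$. It is a forgetful map on pure braids, and it takes local elements to local elements. Hence $\rho\phi_4=\phi\rho$.

The map $\rho$ kills $\Pi$. On $K$ it is induced by multiplication by 2,
$$(E\setminus E[2])/\pm1\longrightarrow[(E\setminus0)/\pm1].$$
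This is a Galois covering with group $E[2]$. So $\rho$ identifies $\widehat K$ with a normal subgroup of index four in $\widehat W$. It follows that $\overline G=\widehat\Pi\rtimes\widehat K$ and $\ker\rho=\widehat\Pi$.

The covering is unramified at its four cusps. Therefore $\rho(a)=h\sigma^{\pm1}h^{-1}$ for some $h\in W$, which we fix. Since $\phi$ acts trivially on the abelianization of $\widehat W$, there is a unique $k_\phi\in\widehat K$ with
$$\rho(k_\phi)=\phi(h)h^{-1}.\tag{2}$$

**Lemma 3.** $\phi_4(a)=k_\phi\,a\,k_\phi^{-1}$.

*Proof.* Since $\phi$ fixes $\sigma$, both sides have the same image under $\rho$. So $\phi_4(a)=g\,k_\phi ak_\phi^{-1}$ with $g\in\widehat\Pi$.

As $\phi_4(c)=c$, property 1 shows that $g$ commutes with $c$. We have $\widehat\Pi=\widehat W\amalg\overline{\langle c\rangle}$, so (HR) gives $g=c^\nu$ with $\nu\in\widehat{\mathbb Z}$.

Conjugation by $\phi_4(a)$ acts on $\widehat\Pi$ as $\Phi T\Phi^{-1}$. By property 2, it induces the identity on the quotient $p(\widehat\Pi)=\widehat W$, and so does conjugation by $k_\phi ak_\phi^{-1}$. Hence $p(g)=\sigma^\nu$ is central in $\widehat W$. By (HR) the centre is trivial, so $\sigma^\nu=1$.

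In the completed infinite dihedral group obtained by killing $s_3$, the element $\sigma$ generates a copy of $\widehat{\mathbb Z}$. Thus $\nu=0$. ∎

It follows that the automorphism
$$\Psi=(\operatorname{Ad}k_\phi)^{-1}\circ\Phi$$
of $\widehat\Pi$ commutes with $T$.

### Step 4. The fixed subgroup of the twist

Let $H=\langle s_1,s_2,u\rangle$, so that $\Pi=H*\langle s_3\rangle$. The twist $T$ fixes $H$ pointwise and sends $s_3$ to $us_3u^{-1}$.

**Lemma 4.** *The fixed subgroup of $T$ in $\widehat\Pi$ is $\widehat H$.*

*Proof.* It suffices to show that $T$ fixes no nontrivial element of the kernel of the retraction $\widehat\Pi\to\widehat H$ that kills $s_3$.

The group $\widehat\Pi$ is the inverse limit of the groups $A\amalg\langle s_3\rangle$, where $A$ runs over the finite quotients of $\widehat H$ in which $u$ has order $d>1$. The kernel $N$ of $A\amalg\langle s_3\rangle\to A$ is the free product of the groups $\langle vs_3v^{-1}\rangle$, for $v\in A$. The twist permutes these factors by $v\mapsto vu$, which is a free action of $\mathbb Z/d$.

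Consequently $N\rtimes\mathbb Z/d$ is the free product of $\mathbb Z/d$ and $|A|/d$ groups of order two. By (HR), $T$ fixes only the identity of $N$. Now pass to the limit. ∎

Since $\Psi$ commutes with $T$, we conclude that $\Psi(\widehat H)=\widehat H$.

### Step 5. Reconstruction of $\phi$

Because $\phi(s_3)$ is conjugate to $s_3$, the automorphism $\phi$ descends to the completed dihedral group on $s_1,s_2$. The induced automorphism fixes $s_1s_2$, the image of $\sigma$, and sends $s_1$ to a conjugate. It is therefore conjugation by $(s_1s_2)^{\mu_\phi}$ for a unique $\mu_\phi\in\widehat{\mathbb Z}$.

The braid $\tau_1^2$ conjugates $s_1,s_2$ by $s_1s_2$ and fixes $s_3$. Checking on the four generators of $\Pi$ gives
$$q\Phi=(\tau_1^2)^{\mu_\phi}\,q.$$
Define
$$\Xi(\phi)=\beta(k_\phi)^{-1}\,(\tau_1^2)^{\mu_\phi}\in\widehat{\Gamma^0}.\tag{3}$$
Properties 2 and 3 now give
$$p\Psi=\phi\,p,\qquad q\Psi=\Xi(\phi)\,q .$$

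The maps $p$ and $q$ agree on $\widehat H$, because both send $u$ to $s_3$. They map $\widehat H$ onto $\widehat W$. For $g\in\widehat H$ we have $\Psi(g)\in\widehat H$, and so
$$\phi(p(g))=p(\Psi(g))=q(\Psi(g))=\Xi(\phi)(p(g)).$$
Thus $\phi$ is the automorphism induced by $\Xi(\phi)$. This proves surjectivity.

The map $\Xi:\mathcal R^0\to\widehat{\Gamma^0}$ is continuous. Suppose $\phi$ comes from an element $\gamma$ of the discrete group $\Gamma^0$. Then $k_\phi\in K$ and $\mu_\phi\in\mathbb Z$, so $\Xi(\phi)\in\Gamma^0$. The action of $\Gamma$ on $W\subset\widehat W$ is faithful, so $\Xi(\phi)=\gamma$. By density, $\Xi$ is a left inverse of $\widehat{\Gamma^0}\to\mathcal R^0$. This proves injectivity, and with it Theorem A. ∎

## 4. Proof of Theorem B

In this section all groups are pro-2. By Theorem A and Enriquez's split exact sequence, it suffices to prove that $GT\cong\operatorname{Gal}(\Omega/\mathbb Q)$ under the Galois action.

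### Known facts

Let $\mathcal F$ be the free pro-2 group on $x,y$, with closed lower central series $\mathcal F^n$. Write $(g,h)=g^{-1}h^{-1}gh$.

An element $g\in GT$ is a pair $(\lambda_g,f_g)\in\mathbb Z_2^\times\times\mathcal F^2$ satisfying Drinfeld's equations. It acts on $\mathcal F$ by $x\mapsto x^{\lambda_g}$ and $y\mapsto f_g^{-1}y^{\lambda_g}f_g$. Composition gives $f_{gh}=f_g\,g(f_h)$.

The Ihara bracket of two Lie polynomials in $X,Y$ is
$$\{\psi,\chi\}=[\psi,\chi]+D_\psi\chi-D_\chi\psi,\qquad D_\psi X=0,\quad D_\psi Y=[Y,\psi].$$
Put $L_n=\mathfrak{grt}(\mathbb Q_2)_n\cap\operatorname{Lie}_{\mathbb Z_2}(X,Y)$, where $n$ is the degree. We use three standard facts [Dr, Ih].

* **(a)** $f_g\equiv(x,y)^{\pm(\lambda_g^2-1)/24}$ modulo $\mathcal F^3$.
* **(b)** For $n\ge3$, the sets $\mathcal G^n=\{g:\lambda_g=1,\ f_g\in\mathcal F^n\}$ are normal subgroups, and $(\mathcal G^m,\mathcal G^n)\subset\mathcal G^{m+n}$. The leading term $\ell_n(g)$ of $f_g$ embeds $\mathcal G^n/\mathcal G^{n+1}$ in $L_n$, and takes commutators to Ihara brackets.
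* **(c)** The Galois action gives a homomorphism $\operatorname{Gal}(\Omega/\mathbb Q)\to GT$. Its component $\lambda$ is the cyclotomic character, and complex conjugation $c$ maps to $(-1,1)$.

By (a), $\ker\lambda=\mathcal G^3$. We also use the following result.

**Theorem** (Willwacher [Wi, Theorem 1.3], building on [OA]). *Let $\mathfrak{grt}(\mathbb F_2)$ be the space of Lie polynomials over $\mathbb F_2$ satisfying the antisymmetry, three-cycle, cabling and pentagon equations. Under the Ihara bracket it is the free Lie algebra on*
$$\bar\sigma_3=[X+Y,[X,Y]],\qquad\bar\sigma_{m+2}=\{[X,Y],\bar\sigma_m\}\quad(m=3,5,\dots).$$

The lattice $L_n$ is saturated, so $L_n/2L_n$ embeds in $\mathfrak{grt}(\mathbb F_2)_n$.

### Reduction to a free product

Choose $\gamma\in\operatorname{Gal}(\Omega/\mathbb Q)$ with $\lambda_\gamma=5$. Every quadratic subfield of $\Omega$ lies in $\mathbb Q(\zeta_8)$, so $c$ and $\gamma$ generate $\operatorname{Gal}(\Omega/\mathbb Q)$. We obtain maps
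$$\widetilde{\mathcal G}=\mathbb Z/2\amalg\mathbb Z_2\twoheadrightarrow\operatorname{Gal}(\Omega/\mathbb Q)\to GT,$$
and it suffices to show that the composite is bijective.

Let $N$ be the closed commutator subgroup of $\widetilde{\mathcal G}$. The character $\lambda$ identifies $\widetilde{\mathcal G}/N$ with $\mathbb Z_2^\times$. So we must show that $N\to\mathcal G^3$ is bijective. We use the same letters for elements of $\widetilde{\mathcal G}$ and their images in $GT$.

### Construction of generators

Embed $\mathcal F$ in $\mathbb F_2\langle\!\langle X,Y\rangle\!\rangle$ by $x=1+X$ and $y=1+Y$, and let $I$ be the augmentation ideal. Every element of $GT$ acts trivially on $I^n/I^{n+1}$. The composition formula gives two rules.

* **(i)** If $f_{gh}-f_{hg}\equiv\psi\pmod{I^{n+1}}$ with $\psi$ homogeneous of degree $n$, then $f_{(g,h)}\equiv1+\psi\pmod{I^{n+1}}$.
* **(ii)** If $v\in\mathcal G^n$, then $f_{v^2}\equiv f_v^2\equiv1\pmod{I^{2n}}$.

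We construct elements $g_m\in N$, for odd $m\ge3$, whose images lie in $\mathcal G^m$ and satisfy $\ell_m(g_m)\equiv\bar\sigma_m\pmod2$.

Put $C=[X,Y]$. By (a), $f_\gamma\equiv1+C\pmod{I^3}$. Modulo $I^3$, the element $c$ sends $X$ to $X+X^2$ and $Y$ to $Y+Y^2$. Hence
$$f_{c\gamma}-f_{\gamma c}=c(f_\gamma)-f_\gamma\equiv[X^2,Y]+[X,Y^2]=\bar\sigma_3\pmod{I^4}.$$
By (i), we may take $g_3=(c,\gamma)$.

Suppose $g_3,\dots,g_m$ have been constructed, and give $g_i$ weight $i$. By Willwacher's theorem and Nakayama's lemma, for $3\le n\le m+1$ every element of $L_n$ is the leading term of a product of 2-adic powers of iterated commutators of weight $n$ in these elements. (A generator counts as a commutator of length one.)

Modulo $I^4$ we have $\gamma(X)\equiv X$ and $\gamma(Y)\equiv Y+[Y,C]$. Therefore, modulo $I^{m+3}$,
$$f_\gamma\,\gamma(f_{g_m})-f_{g_m}\,g_m(f_\gamma)\equiv[C,\bar\sigma_m]+D_C\bar\sigma_m+D_{\bar\sigma_m}C=\bar\sigma_{m+2}.$$
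By (i), the element $h=(\gamma,g_m)\in\mathcal G^m$ satisfies
$$f_h\equiv1+\bar\sigma_{m+2}\pmod{I^{m+3}}.\tag{4}$$

In particular $\ell_m(h)\in2L_m$. Choose a product $v$ as above, of weight $m$, with $hv^2\in\mathcal G^{m+1}$. Since $2m\ge m+3$, rule (ii) shows that $hv^2$ still satisfies (4). So $\ell_{m+1}(hv^2)\in2L_{m+1}$, and we can choose $v'$ of weight $m+1$ with
$$g_{m+2}:=(\gamma,g_m)\,v^2v'^2\in\mathcal G^{m+2}.$$
This element again satisfies (4), as required.

### Conclusion

The $g_m$ tend to $1$. Indeed, induction shows that $g_m$ lies in term $(m+1)/2$ of the Zassenhaus filtration of $\widetilde{\mathcal G}$.

They also generate $N$. The group $N$ is normally generated by $g_3$, and $cg_3c^{-1}=g_3^{-1}$. So the Frattini quotient of $N$ is generated by $g_3$ as a module over $\mathbb F_2[[\gamma-1]]$. In this quotient $g_{m+2}=(1+\gamma^{-1})g_m$, so the $g_m$ generate it topologically.

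Let $\mathcal S$ be the free pro-2 group on a sequence $g_3,g_5,\dots$ converging to $1$. We have maps
$$\mathcal S\twoheadrightarrow N\to\mathcal G^3 .$$
Filter $\mathcal S$ by commutator weight. The associated graded is the free Lie algebra over $\mathbb Z_2$ on the $g_m$. By Willwacher's theorem, its reduction modulo 2 maps isomorphically to $\mathfrak{grt}(\mathbb F_2)$, and hence to $\bigoplus L_n/2L_n$.

The graded pieces are finite free $\mathbb Z_2$-modules, so the free Lie algebra maps isomorphically to $\bigoplus L_n$. By (b), $\mathcal S\to\mathcal G^3$ is bijective on graded pieces, and hence bijective. Therefore $N\to\mathcal G^3$ is bijective. ∎

## 5. Proof of Theorem C

### The two sets of equations

Let $\alpha$ be a Lie polynomial in $a,b$ of degree $r\ge1$ in $b$. It can be written uniquely as
$$\alpha=\sum A_{k_1,\dots,k_r}\,(\operatorname{ad}_a^{k_1}b)\cdots(\operatorname{ad}_a^{k_r}b).$$
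Put
$$F(u_1,\dots,u_r)=\frac{\sum A_{k_1,\dots,k_r}u_1^{k_1}\cdots u_r^{k_r}}{u_1\cdots u_r\,(u_1+\dots+u_r)} .$$

A function is *alternal* if its sum over the shuffles of any two nonempty sequences of variables vanishes. The function $F$ is alternal, because $\alpha$ is a Lie polynomial in the $\operatorname{ad}_a^kb$. By definition [LMS, §4.1], $\alpha\in\mathfrak{ds}_{ell}$ if
$$F(v_r,\ v_{r-1}-v_r,\ \dots,\ v_1-v_2)$$
becomes alternal after adding a constant. The convention of [LMS] replaces $u$ by $-u$, which does not affect this condition.

For any function of $r$ variables, write
$$F[z_0,\dots,z_r]=F(z_0-z_1,\dots,z_{r-1}-z_r).$$
Reversing the arguments of an alternal function multiplies it by $(-1)^{r-1}$. So the condition says that
$$J(v_1,\dots,v_r)=F[v_1,\dots,v_r,0]$$
is alternal up to a constant.

The Lie algebra $\mathfrak t_{1,3}$ has generators $a_i,b_i$ and $t_{ij}=t_{ji}$. Its relations, for $\{i,j,k\}=\{1,2,3\}$, are
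$$\sum a_i=\sum b_i=0,\quad[a_i,a_j]=[b_i,b_j]=0,\quad[a_i,b_j]=t_{ij},\quad[a_k,t_{ij}]=[b_k,t_{ij}]=0.$$
Let $D\in\mathfrak{grt}_{ell}$ and $\alpha=D(a)$. One of Enriquez's defining equations [En] has the form
$$[a_1,\alpha(a_3,b_3)]-[a_3,\alpha(a_1,b_1)]=[a_1,[a_3,\chi]],\tag{5}$$
where $\chi$ is a Lie series in the $t_{ij}$. It says that the induced derivation of $\mathfrak t_{1,3}$ respects $[a_1,a_3]=0$. We use only this equation. Taking bihomogeneous components, we may assume that $\alpha$ is a polynomial of degree $r\ge1$ in $b$.

### A module over $\mathfrak t_{1,3}$

Let $\mathcal B=\bigoplus_{p,q\ge0}\mathcal B_{p,q}$, with $\mathcal B_{p,q}=\mathbb Q(u_1,\dots,u_{p+q})$. Think of a word with $p$ letters of one colour followed by $q$ letters of another.

For $G\in\mathcal B_{p,q}$ and $G'\in\mathcal B_{p',q'}$, put $GG'=0$ if $q>0$ and $p'>0$. Otherwise put
$$GG'=G(u_1,\dots,u_{p+q})\,G'(u_{p+q+1},\dots)\in\mathcal B_{p+p',q+q'}.$$
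This makes $\mathcal B$ an associative algebra.

Define derivations $a_1,a_2,a_3$ of $\mathcal B$, acting on $\mathcal B_{p,q}$ as multiplication by
$$-(u_{p+1}+\dots+u_{p+q}),\qquad-(u_1+\dots+u_p),\qquad u_1+\dots+u_{p+q}$$
respectively.

For $f\in\mathbb Q[s,s^{-1}]$, let $T_{32}(f)$ be left multiplication by $f(u_1)\in\mathcal B_{1,0}$, and let $T_{31}(f)$ be left multiplication by $f(u_1)\in\mathcal B_{0,1}$. For $p,q\ge1$, put
$$(T_{12}(f)G)_{p,q}=f(-u_{p+1})\,G_{p,q-1}(u')-f(u_p)\,G_{p-1,q}(u'),$$
where $u'=(u_1,\dots,u_p+u_{p+1},\dots,u_{p+q})$. The components with $pq=0$ are zero.

The operator $T_{12}(f)$ is a derivation. In a nonzero product, each of its two terms acts on the one factor containing the letter that is split. All other terms of the Leibniz rule have their colours in the wrong order and vanish.

Put $T_{ji}(f(s))=T_{ij}(f(-s))$. For distinct $i,j,k$ the definitions give
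$$[a_i,T_{ij}(f)]=T_{ij}(sf),\qquad[a_k,T_{ij}(f)]=0.$$
With $(w_1,w_2,w_3)=(u_2,u_1,-u_1-u_2)$, they also give
$$[T_{ki}(f),T_{kj}(g)]=-\operatorname{sgn}(k,i,j)\,f(w_i)g(w_j),\tag{6}$$
where the right side means left multiplication by an element of $\mathcal B_{1,1}$. Indeed, the three cases of (6) are
$$\begin{aligned}
[T_{32}(f),T_{31}(g)]&=f(u_1)g(u_2),\\
[T_{12}(f),T_{13}(g)]&=-f(u_1)g(-u_1-u_2),\\
[T_{21}(f),T_{23}(g)]&=f(u_2)g(-u_1-u_2).
\end{aligned}$$

**Lemma 5.** *The operators $a_i$, $t_{ij}=T_{ij}(1)$ and $b_j=\sum_{i\ne j}T_{ij}(s^{-1})$ define a representation of $\mathfrak t_{1,3}$.*

*Proof.* The relations involving an $a_i$ are immediate. We have $\sum b_j=0$ because $s^{-1}$ is odd. By (6),
$$[b_k,t_{ij}]=-\frac{\operatorname{sgn}(i,k,j)+\operatorname{sgn}(j,k,i)}{w_k}=0,\qquad[b_1,b_2]=-\frac{w_1+w_2+w_3}{w_1w_2w_3}=0 .$$
The remaining brackets $[b_i,b_j]$ vanish because $\sum b_j=0$. ∎

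### Evaluating the equation

Apply (5) to $1\in\mathcal B$, and take the component in $\mathcal B_{p,q}$ with $p+q=r$ and $q\ge1$. Write $u_i=z_{i-1}-z_i$. On this component, $a_1$ acts by $z_r-z_p$ and $a_3$ acts by $z_0-z_r$. Also $a_i(1)=0$.

Since $\operatorname{ad}_{a_3}^kb_3=-(T_{31}+T_{32})(s^{k-1})$, we have
$$\bigl(\alpha(a_3,b_3)1\bigr)_{p,q}=(-1)^r(z_0-z_r)\,F[z_0,\dots,z_r].\tag{7}$$

Similarly $\operatorname{ad}_{a_1}^kb_1=-S(s^{k-1})$, where $S=T_{12}+T_{13}$. The components of $S(f)G$ with $q=0$ vanish. For $q\ge1$,
$$(S(f)G)_{p,q}[z]=f(z_{p+1}-z_p)\,G_{p,q-1}[z']-f(z_{p-1}-z_p)\,G_{p-1,q}[z'].$$
Here $z'$ is $z$ with $z_p$ deleted, and the second term is absent if $p=0$.

Let $\Sigma_p$ be the set of sequences $\xi=(\xi_0,\dots,\xi_r)$ such that $\xi_0=z_p$, $\xi_r=z_r$, and $(\xi_1,\dots,\xi_{r-1})$ is a shuffle of $(z_{p-1},\dots,z_0)$ with $(z_{p+1},\dots,z_{r-1})$. Induction on $r$ gives
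$$\bigl(S(f_1)\cdots S(f_r)1\bigr)_{p,q}=(-1)^p\sum_{\xi\in\Sigma_p}\ \prod_{i=1}^rf_i(\xi_i-\xi_{i-1}).$$
The two terms of the recursion correspond to the two possible values of $\xi_1$. The vanishing for $q=0$ forces $z_r$ to come last. Hence
$$\bigl(\alpha(a_1,b_1)1\bigr)_{p,q}=(-1)^{r+p}(z_r-z_p)\sum_{\xi\in\Sigma_p}F[-\xi].\tag{8}$$

The operators $t_{ij}$ take constant functions to constant functions, so every component of $\chi(1)$ is constant. Substitute (7) and (8) in (5), and divide by $(-1)^r(z_r-z_p)(z_0-z_r)$. We obtain constants $c_p$ with
$$F[z]-(-1)^p\sum_{\xi\in\Sigma_p}F[-\xi]=c_p\qquad(0\le p<r).$$

For $p=0$ this says that the odd function $F(u)-F(-u)$ is constant. So $F$ is even. Setting $z=(v_1,\dots,v_r,0)$ now gives
$$J(v_1,\dots,v_r)-(-1)^p\sum_{\omega}J(v_{p+1},\omega)=c_p,\tag{9}$$
where $\omega$ runs over the shuffles of $(v_p,\dots,v_1)$ with $(v_{p+2},\dots,v_r)$.

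### Alternality

There is nothing to prove if $r=1$, so let $r\ge2$. Let $\kappa$ be the average of $J$ over all permutations of its variables. Averaging (9) gives
$$\Bigl(1-(-1)^p\binom{r-1}{p}\Bigr)\kappa=c_p .$$
For $p=1$ this reads $r\kappa=c_1$, so $\kappa$ is constant. It follows that $J_0=J-\kappa$ satisfies (9) with every right side equal to zero.

Let $X_1,\dots,X_r$ be noncommuting letters. Expand the left-normed bracket $[\cdots[X_1,X_{i_2}],\dots,X_{i_r}]$. The result is the sum of the terms $(-1)^{|\eta|}\,\overleftarrow{\eta}\,X_1\,\eta'$ over all splittings of $X_{i_2}\cdots X_{i_r}$ into complementary subwords $\eta,\eta'$, where the arrow denotes reversal. The homogeneous equations (9) therefore say that
$$\sum_{\pi\in S_r}J_0(v_{\pi1},\dots,v_{\pi r})\,X_{\pi1}\cdots X_{\pi r}=\sum_{\pi1=1}J_0(v_{\pi1},\dots,v_{\pi r})\,[\cdots[X_1,X_{\pi2}],\dots,X_{\pi r}].$$

The left side is thus a Lie polynomial, so its coefficients vanish on all nontrivial shuffles. Hence $J_0$ is alternal, and $\alpha\in\mathfrak{ds}_{ell}$.

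Finally, $D\mapsto D(a)$ is injective in positive degree [LMS, §§2.1, 3.2]. It preserves brackets, because the bracket of $\mathfrak{ds}_{ell}$ is defined by transporting the bracket of derivations [LMS, §4.1]. This proves Theorem C. ∎
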